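\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ot}{\otimes}
\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\Aut}{\operatorname{Aut}}
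\newcommand{\SAut}{\operatorname{SAut}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\EL}{\operatorname{EL}}
\newcommand{\GL}{\operatorname{GL}}

\begin{document}

\begin{center}
{\boldmath\LARGE\bf Kazhdan envelopes of MF algebras and\\[0.5ex] Connes embeddable II$_1$ factors}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
We construct a finitely presented group $\Gamma$ with property~(T) and elements $c_1,c_2,\ldots \in \Gamma$ such that every tuple of unitary matrices, repeated with a suitable multiplicity, is the image of $(c_1,\ldots,c_k)$ under arbitrarily good operator norm approximate representations of $\Gamma$. We deduce that every separable MF algebra embeds into an MF algebra generated by a Kazhdan group, that every countable MF (resp.\ hyperlinear) group embeds into an MF (resp.\ hyperlinear) Kazhdan group, and that every separable Connes embeddable tracial von Neumann algebra embeds into a Connes embeddable II$_1$ factor with property~(T).
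\end{abstract}

\section{Introduction}

A class of groups or operator algebras is \emph{embedding universal} if every countable group, respectively every separable algebra, embeds into one of its members. Kazhdan's property~(T) defines such a class, both for groups and for II$_1$ factors. This paper is about the same problem for objects that can be \emph{approximated by matrices}: if a group or an algebra has matrix approximations, does it embed into one that has property~(T) and still has matrix approximations? We prove that the answer is yes, both for the operator norm and for the normalized Hilbert--Schmidt norm.

We first recall what is known. Olshanskii and Delzant proved in \cite{Ols95,Del96} that nonelementary hyperbolic groups are SQ-universal, so that every countable group is a subgroup of a Kazhdan group. Atkinson, Goldbring and Kunnawalkam Elayavalli asked in \cite{AGK20} whether the II$_1$ factors with property~(T), in the sense of \cite{CJ85}, are embedding universal. Chifan, Drimbe and Ioana showed in \cite[Theorem A]{CDI22} that they are, and this is the result closest to ours. They embed a given factor $M$ into a cocycle crossed product of an infinite tensor power of $M$, built from a wreath-like product of groups. These constructions rest on small cancellation and Dehn filling. They provide no matrix approximations of the larger object, even when the smaller one has them.

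The existence of such approximations is a real restriction. There are II$_1$ factors that are not Connes embeddable \cite{JNVWY20}, and groups that are neither MF nor hyperlinear, see \cite{Eck26,FSS26} and the references there. For groups, the obstructions come precisely from property~(T). Several other results show that property~(T) leaves little room for matrix models. A Kazhdan group has only finitely many unitary representations in each dimension \cite{Wan75}, it is residually finite as soon as it has the factorization property \cite{Kir94}, and property~(T) factors are strongly $1$-bounded \cite{HJK21}. In the opposite direction, Thom gave in \cite{Tho10} examples of hyperlinear Kazhdan groups that are not residually finite. We know of no result in the literature that embeds an arbitrary hyperlinear or MF group into a Kazhdan group of the same kind, or that gives the Connes embeddable version of \cite[Theorem A]{CDI22}.

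Our main result says that, once multiplicities are allowed, one Kazhdan group accommodates all tuples of unitary matrices. We denote by $\|\,\cdot\,\|$ the operator norm.

\begin{letterthm}\label{thm.A}
There exist a finitely presented group $\Gamma$ with property~(T) and a sequence $(c_j)_{j \geq 1}$ in $\Gamma$ with the following property. For all $d,k \in \N$, all $u_1,\ldots,u_k \in \cU(d)$, every finite subset $F \subset \Gamma$ and every $\eps > 0$, there exist $r \in \N$ and a map $\vphi : \Gamma \to \cU(\C^d \ot \C^r)$ such that
$$\vphi(c_j) = u_j \ot 1 \quad\text{for all $j \leq k$,}\qquad \|\vphi(gh) - \vphi(g)\vphi(h)\| < \eps \quad\text{for all $g,h \in F$.}$$
\end{letterthm}

One cannot ask that $\vphi$ is a representation, nor that $r$ is independent of $(F,\eps)$, see Remark~\ref{rem.sharp}.

For a sequence of positive integers $(d_m)$, write
$$\cQ(d_m) = \prod_m M_{d_m}(\C) \Big/ \bigoplus_m M_{d_m}(\C)$$
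for the C$^*$-algebra of bounded sequences modulo the sequences that tend to zero in norm. A separable C$^*$-algebra is \emph{MF} if it embeds into some $\cQ(d_m)$, see \cite{BK97}. A countable group is \emph{MF} if it embeds into the unitary group of some $\cQ(d_m)$, and \emph{hyperlinear} if it embeds into the unitary group of a tracial ultraproduct $\prod_\omega M_{d_m}(\C)$. In the next two statements, $\Gamma$ is the group of Theorem~\ref{thm.A}.

\begin{letterthm}\label{thm.B}
\begin{enumerate}
\item Every separable MF algebra embeds into an MF algebra that is generated by a unitary representation of $\Gamma$.
\item Every countable MF group embeds into an MF group with property~(T).
\item Every countable hyperlinear group embeds into a hyperlinear group with property~(T).
\end{enumerate}
The Kazhdan groups in 2 and 3 can be chosen to be quotients of $\Gamma$.
\end{letterthm}

For instance, every countable amenable group is a subgroup of a hyperlinear Kazhdan group.

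A tracial von Neumann algebra with separable predual is \emph{Connes embeddable} if it has a trace preserving embedding into the ultrapower $R^\omega$ of the hyperfinite II$_1$ factor or, equivalently, into a tracial ultraproduct of matrix algebras.

\begin{letterthm}\label{thm.C}
Every Connes embeddable tracial von Neumann algebra with separable predual has a trace preserving embedding into a Connes embeddable II$_1$ factor $N$ with property~(T). One may choose $N$ to be generated by a unitary representation of $\Gamma$.
\end{letterthm}

Let us explain how Theorem~\ref{thm.A} is proved. We choose a finite set $E$ and a map $\theta : E \to \cU(d)$ that is so evenly distributed that left multiplication by any unitary $u$ is approximated by a permutation $\pi$ of $E$. If $s$ is the block diagonal unitary on $\C^d \ot \ell^2(E)$ with blocks $\theta(a)$, the commutator $\pi^{-1} s \pi s^{-1}$ is close to $u \ot 1$. This finite version of Fell's absorption principle reduces an arbitrary tuple of unitaries to a tuple of permutations and the single unitary $s$.

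It is not enough to place the permutations in a Kazhdan group $\Lambda$, because adjoining $s$ may destroy property~(T). We therefore use $n$ independent copies $s_1,\ldots,s_n$ of $s$. The multiplication of $\cU(d)$ is also approximated by permutations, so that we can make all primitive words in the $s_i$ conjugate under $\Lambda$. The $2^n$ ordered products of the $s_i$ then move a $\Lambda$-invariant vector to the vertices of a regular simplex. If each generator of $\Lambda$ changes at most one of the $s_i$, the barycenter of this simplex is invariant up to a relative error of order $2^{-n/2}$. This gives property~(T), provided that the Kazhdan constant of $\Lambda$ decays only polynomially in $n$. The averaging argument is in Section~\ref{sec.adjoin}. The main work, in Section~\ref{sec.local}, is to construct a permutation group that has such local generators, has a polynomial Kazhdan constant, and performs arbitrarily prescribed operations on pairs of coordinates.

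The two substantial results that we use are the Kazhdan constants for $\SAut(\F_n)$, obtained by Kaluba, Kielak and Nowak \cite{KKN21} with a computer assisted proof, and those for elementary matrix groups, obtained by Ershov and Jaikin-Zapirain \cite{EJ10}. Several of our tools have earlier relatives. Deducing property~(T) from averages over subgroups is the method of \cite{DJ02,EJ10}. The action of $\SAut(\F_n)$ on $n$-tuples in a finite group is the product replacement action of \cite{LP01}. Permutations that change one coordinate as a function of the others are used to build expanders and Kazhdan groups in \cite{Kas07,CK23}. Using commutators to compute with registers whose content is unknown is a technique from complexity theory, see \cite{BC92,BCKLS14}.

We leave two questions open. The factors in \cite{CDI22} can be chosen with trivial fundamental group and trivial outer automorphism group, and we do not know whether this is possible in Theorem~\ref{thm.C}. We also do not know whether $\vphi$ in Theorem~\ref{thm.A} can be a genuine representation if we only ask that $\vphi(c_j)$ is close to $u_j \ot 1$.

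\section{Adjoining generators to a Kazhdan group}\label{sec.adjoin}

Given a unitary representation of a group $G$, we write $g \xi$ for the action on vectors. For a subgroup $\Lambda < G$, we denote by $P_\Lambda$ the orthogonal projection onto the $\Lambda$-invariant vectors. For a finite subset $S \subset G$, we put $\delta_S(\xi) = \max_{s \in S} \|s \xi - \xi\|$.

\begin{definition}
Let $S$ be a finite subset of a group $\Lambda$. We denote by $L(\Lambda,S) \in [1,+\infty]$ the infimum of all $L \geq 1$ such that $\|\xi - P_\Lambda \xi\| \leq L \, \delta_S(\xi)$ for every vector $\xi$ in every unitary representation of $\Lambda$.
\end{definition}

Thus, $L(\Lambda,S) = \max\{1,1/\kappa\}$, where $\kappa$ is the Kazhdan constant of $(\Lambda,S)$. If $L(\Lambda,S)$ is finite, then $\Lambda$ has property~(T). The number $L(\Lambda,S)$ does not increase when we pass to a quotient of $\Lambda$.

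\begin{theorem}[{\cite{KKN21} and \cite[Theorem 6.2]{EJ10}}]\label{thm.known}
There is a constant $C_0$ such that the following holds for all $n \geq 7$.
\begin{enumerate}
\item Let $a_1,\ldots,a_n$ be a basis of the free group $\F_n$. Let $S$ be the set of the Nielsen transvections $a_i \mapsto a_j^{\pm 1} a_i$ and $a_i \mapsto a_i a_j^{\pm 1}$ with $i \neq j$, and let $\SAut(\F_n)$ be the group that they generate. Then $L(\SAut(\F_n),S) \leq C_0 \sqrt{n}$.
\item Let $\mathcal{R}$ be a unital ring generated by $X_0 = 1, X_1,\ldots,X_l$. Let $\EL_n(\mathcal{R})$ be the group generated by all elementary matrices and let $S$ be the set of elementary matrices whose off-diagonal entry is one of $X_0,\ldots,X_l$. Then $L(\EL_n(\mathcal{R}),S) \leq C_0 \sqrt{n+l}$.
\end{enumerate}
\end{theorem}

The goal of this section is to prove two criteria for enlarging a Kazhdan group. In both of them, $\Lambda$ is a subgroup of a group $G$, the set $S \subset \Lambda$ is finite, $L = L(\Lambda,S)$ and $n \geq 3$. We denote by $\K$ the field with two elements and by $e_{ij}$ the matrix units.

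\begin{proposition}\label{prop.abelian}
Let $p \in \{1,n\}$ and let $t$ be a homomorphism from the additive group $M_{n,p}(\K)$ to $G$. Put $T = \{t(e_{ij}) \mid i \leq n, j \leq p\}$. Make the following assumptions.
\begin{enumerate}
\item The elements $t(A)$, with $A$ of rank one, are all conjugate by elements of $\Lambda$.
\item For every $s \in S$, one can select two rows and, if $p = n$, one column, such that $s$ commutes with $t(e_{ij})$ for all positions $(i,j)$ outside the selected rows and column.
\end{enumerate}
If $48 n L \leq 2^{n/2}$, then $L(\langle \Lambda,T \rangle, S \cup T) \leq 7 n L$.
\end{proposition}

Recall that an element of $\F_n = \langle a_1,\ldots,a_n \rangle$ is \emph{primitive} if it belongs to a basis.

\begin{proposition}\label{prop.free}
Let $\sigma : \F_n \to G$ be a homomorphism and put $s_i = \sigma(a_i)$. Make the following assumptions.
\begin{enumerate}
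\item The elements $\sigma(w)$, with $w$ primitive, are all conjugate by elements of $\Lambda$.
\item Every element of $S$ commutes with $s_i$ for all indices $i$ but at most one.
\end{enumerate}
If $12 L \leq 2^{n/2}$, then $\langle \Lambda, s_1,\ldots,s_n \rangle$ has property~(T).
\end{proposition}

Both propositions follow from the next two lemmas.

\begin{lemma}\label{lem.iterate}
Let $T \subset G$ be finite, $C \geq 1$ and $L < \infty$. Assume that for every $\Lambda$-invariant vector $\eta$ in a unitary representation of $\langle \Lambda,T\rangle$, there is a vector $\zeta$ with
$$\|\zeta - \eta\| \leq C \, \delta_T(\eta) \quad\text{and}\quad \delta_{S \cup T}(\zeta) \leq \frac{1}{6L} \, \delta_T(\eta) \; .$$
Then $L(\langle \Lambda,T\rangle, S \cup T) \leq 7 C L$.
\end{lemma}
\begin{proof}
Given $\eta$ and $\zeta$, put $\eta' = P_\Lambda \zeta$. Then $\|\eta' - \zeta\| \leq L \, \delta_S(\zeta) \leq \delta_T(\eta)/6$, so that
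$$\delta_T(\eta') \leq \delta_T(\zeta) + 2 \|\eta' - \zeta\| \leq \delta_T(\eta)/2 \; .$$
Since $P_\Lambda \eta = \eta$, we also have $\|\eta' - \eta\| \leq \|\zeta - \eta\| \leq C \, \delta_T(\eta)$. Iterating $\eta \mapsto \eta'$, we obtain a Cauchy sequence. Its limit is invariant under $\Lambda$ and $T$, and lies at distance at most $2C \, \delta_T(\eta)$ from $\eta$.

Let now $\xi$ be any vector. Put $\delta = \delta_{S \cup T}(\xi)$ and $\eta = P_\Lambda \xi$. We have $\|\xi - \eta\| \leq L\delta$ and $\delta_T(\eta) \leq (1+2L)\delta \leq 3L\delta$. So there is an invariant vector at distance at most $L\delta + 6CL\delta \leq 7CL\delta$ from $\xi$.
\end{proof}

\begin{lemma}\label{lem.simplex}
Let $(v_x)_{x \in X}$ be a finite family in a Hilbert space with $\|v_x - v_y\| = D$ for all $x \neq y$. For a nonempty $U \subseteq X$, write $v_U = |U|^{-1} \sum_{x \in U} v_x$. Then $\|v_U - v_X\| \leq D / \sqrt{2|U|}$.
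\end{lemma}
\begin{proof}
Write $v_U - v_X = \sum_x \alpha_x v_x$ with $\alpha = |U|^{-1} 1_U - |X|^{-1} 1_X$. Since $\sum_x \alpha_x = 0$,
$$\Bigl\| \sum_x \alpha_x v_x \Bigr\|^2 = - \frac{1}{2} \sum_{x,y} \alpha_x \alpha_y \|v_x - v_y\|^2 = \frac{D^2}{2} \sum_x \alpha_x^2 = \frac{D^2}{2} \Bigl(\frac{1}{|U|} - \frac{1}{|X|}\Bigr) \; . \qedhere$$
\end{proof}

In the following proofs, we use that for a $\Lambda$-invariant vector $\eta$, the number $\|g \eta - \eta\|$ does not change when $g$ is conjugated by an element of $\Lambda$.

\begin{proof}[Proof of Proposition~\ref{prop.abelian}]
Let $\eta$ be $\Lambda$-invariant and put $D = \delta_T(\eta)$. By assumption~1, $\|t(A)\eta - \eta\| = D$ for all $A$ of rank one. For a set $I$ of positions, let $P_I$ be the average of the operators $t(A)$ over all matrices $A$ supported in $I$. These are orthogonal projections and $P_I P_J = P_{I \cup J}$. Let $P$ be the average over all of $M_{n,p}(\K)$ and put $\zeta = P\eta$. Then $\zeta$ is $T$-invariant. Every matrix is a sum of at most $n$ matrices of rank one, so that $\|\zeta - \eta\| \leq nD$.

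By a \emph{line}, we mean a column or, if $p=n$, a row. Every line $\ell$ has $n$ positions and every nonzero matrix supported in $\ell$ has rank one. So the $2^n$ vectors $t(A)\eta$, with $A$ supported in $\ell$, are at mutual distance $D$. If $I$ is a set of positions with $|\ell \setminus I| \leq 2$, Lemma~\ref{lem.simplex} gives
\begin{equation}\label{eq.line}
\|P_{I \cup \ell} \, \eta - P_I \eta\| = \|P_I (P_\ell \, \eta - P_{\ell \cap I} \, \eta)\| \leq 2 \cdot 2^{-n/2} D \; .
\end{equation}

Fix $s \in S$ and let $I$ be the set of positions outside the rows and column selected in assumption~2. Since $s$ fixes $\eta$ and commutes with $P_I$, it fixes $P_I \eta$. We can pass from $I$ to the set of all positions by adjoining at most $2n$ lines, each of which adds at most two positions. Indeed, if $p=1$, we adjoin the only column. If $p=n$, we first adjoin the $n-2$ rows that were not selected and then the $n$ columns. By \eqref{eq.line}, we get that $\|\zeta - P_I\eta\| \leq 4n \, 2^{-n/2} D$. Therefore,
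$$\|s\zeta - \zeta\| \leq 8n \, 2^{-n/2} D \leq \frac{D}{6L} \; .$$
The conclusion follows from Lemma~\ref{lem.iterate} with $C = n$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.free}]
Put $T = \{s_1\}$. By assumption~1, the group $\langle \Lambda,T\rangle$ contains all $s_i$. Let $\eta$ be $\Lambda$-invariant and put $D = \|s_1 \eta - \eta\|$.

Let $X$ be the set of all subsets of $\{1,\ldots,n\}$. For $J \in X$, let $a_J$ be the product of the $a_i$, $i \in J$, in increasing order, and put $v_J = \sigma(a_J)\eta$. If $J \neq J'$, there is a generator that occurs exactly once in the word $a_J^{-1} a_{J'}$, so that this word is primitive. Hence, $\|v_J - v_{J'}\| = D$. Let $\zeta$ be the average of all the $v_J$. Since $v_\emptyset = \eta$, we have $\|\zeta - \eta\| \leq D$.

Denote by $\zeta_i^+$, resp.\ $\zeta_i^-$, the average of the $v_J$ with $i \in J$, resp.\ $i \notin J$. By Lemma~\ref{lem.simplex}, $\|\zeta_i^{\pm} - \zeta\| \leq 2^{-n/2} D$. By assumption~2, every element of $S$ fixes one of the vectors $\zeta_i^-$. We also have $s_1 \zeta_1^- = \zeta_1^+$. It follows that $\delta_{S \cup T}(\zeta) \leq 2 \cdot 2^{-n/2} D \leq D/(6L)$, and Lemma~\ref{lem.iterate} applies with $C=1$.
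\end{proof}

\section{Kazhdan groups generated by local permutations}\label{sec.local}

The following theorem provides the permutation groups to which we will apply Proposition~\ref{prop.free}. We work with a sequence of finite sets, indexed by $m \in \N$. An identity between sequences of maps is understood to hold for every $m$.

\begin{theorem}\label{thm.local}
Let $(E_m)$ be a sequence of finite vector spaces over $\K$ and let $\cG$ be a finitely generated subgroup of $\prod_m \Sym(E_m \times E_m)$. There is a constant $C$ such that for all large enough $n$, there exist nonempty finite sets $Y_m$, maps $x_1,\ldots,x_n : Y_m \to E_m$ and a subgroup $\Lambda < \prod_m \Sym(Y_m)$ with a finite generating set $S$, having the following properties.
\begin{enumerate}
\item We have $L(\Lambda,S) \leq n^C$.
\item For every $s \in S$, we have $x_i \circ s = x_i$ for all indices $i$ but at most one.
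\item For all $\gamma \in \cG$ and $i \neq j$, there is a $\lambda \in \Lambda$ such that $(x_i,x_j) \circ \lambda = \gamma \circ (x_i,x_j)$ and $x_l \circ \lambda = x_l$ for all $l \notin \{i,j\}$.
\end{enumerate}
\end{theorem}

We first describe the construction. All definitions and identities below are given by formulas that do not depend on $m$, so that we drop this index.

Every permutation of a finite set is a product of two permutations with trivial square. After enlarging $\cG$, we may thus assume that $\cG$ is generated by $\gamma_1,\ldots,\gamma_q$ with $\gamma_a^2 = 1$. Put $V = E \times E$ and $Q = \Sym(V)$, and let $W$ be the $\K$-vector space of \emph{all} maps from $V$ to $V$. For $v \in V$, let $\rho_v \in Q$ be the translation by $v$. Define $h_1,h_2 \in W$ by
$$h_1(a,b) = (0,a) \quad\text{and}\quad h_2(a,b) = (b,0) \; .$$
We put $Y = Q^n \times W^n$ and denote its points as $(y,f) = (y_1,\ldots,y_n,f_1,\ldots,f_n)$. We define $x_i, x'_i : Y \to E$ by
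$$y_i(0) = (x_i,x'_i) \; .$$
Let $\cA$ be the set of symbols $\{1,\gamma_1,\ldots,\gamma_q,y_1^{\pm 1},\ldots,y_n^{\pm 1}\}$. At every point of $Y$, a word in $\cA$ defines an element of $Q$. The set $S$ consists of the following five kinds of permutations of $Y$. Each of them replaces one coordinate as indicated and keeps all other coordinates.
\begin{align*}
&\text{(M1)} && y_i \leftarrow y_j^{\pm 1} y_i \quad\text{and}\quad y_i \leftarrow y_i y_j^{\pm 1} && \text{for $i \neq j$,}\\
&\text{(M2)} && y_i \leftarrow \gamma_a \, y_i && \text{for all $i$ and $a \leq q$,}\\
&\text{(M3)} && f_i \leftarrow f_i + f_j \circ z && \text{for $i \neq j$ and $z \in \cA$,}\\
&\text{(M4)} && f_i \leftarrow f_i + h_b && \text{for all $i$ and $b \in \{1,2\}$,}\\
&\text{(M5)} && y_i \leftarrow \rho_{f_j(0)} \, y_i && \text{for all $i,j$.}
\end{align*}
We define $\Lambda$ as the group generated by $S$. The moves (M2) act on each $y_i(0)$ separately. The coordinates $f_j$ are there to carry information from one $y_i(0)$ to another.

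\begin{lemma}\label{lem.polynomial}
For $q$ fixed and $n \to \infty$, we have $L(\Lambda,S) = O(n^{q+4})$.
\end{lemma}
\begin{proof}
Let $S_k$ be the set of moves of the first $k$ kinds, let $\Lambda_k$ be the group that they generate and write $L_k = L(\Lambda_k,S_k)$. We apply Proposition~\ref{prop.abelian} a total of $q+3$ times. Each time, the constant obtained so far is bounded by a polynomial in $n$, so that the numerical assumption of the proposition holds when $n$ is large.

\smallskip\noindent
{\bf Step 1.} Identifying $Q^n$ with the set of homomorphisms $\F_n \to Q$, we get an action of $\SAut(\F_n)$ on $Y$ in which the Nielsen transvections act as the moves (M1). By Theorem~\ref{thm.known}, $L_1 \leq C_0 \sqrt{n}$.

We record one more property of $\Lambda_1$. Let $g : W^n \to Q$ be any map. For $J \subseteq \{1,\ldots,n\}$, denote by $\lambda_{J,g}$ the permutation of $Y$ that replaces $y_i$ by $g(f) \, y_i$ for all $i \in J$. Then
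\begin{equation}\label{eq.conj}
\text{the permutations $\lambda_{J,g}$ with $J \neq \emptyset$ are all conjugate by elements of $\Lambda_1$.}
\end{equation}
Indeed, take distinct $i,j \in J$ and let $\nu$ be the move $y_j \leftarrow y_i^{-1} y_j$. Since $\lambda_{J,g}$ does not change $y_i^{-1} y_j$, we have $\nu \, \lambda_{J,g} = \lambda_{J \setminus \{j\},g} \, \nu$. Any two nonempty sets are connected by such removals and additions of one element.

\smallskip\noindent
{\bf Step 2.} We adjoin the moves (M2) for $a = 1,\ldots,q$ successively. For a column vector $v \in \K^n$, let $t(v)$ be the permutation that replaces $y_i$ by $\gamma_a y_i$ for all $i$ in the support of $v$. Since $\gamma_a^2 = 1$, this defines a homomorphism $t$. The first assumption of Proposition~\ref{prop.abelian}, with $p=1$, holds by \eqref{eq.conj}. A move (M1) with indices $i,j$ commutes with $t(e_l)$ for all $l \notin \{i,j\}$. A previously adjoined move (M2) with index $i$ commutes with $t(e_l)$ for all $l \neq i$. So the second assumption holds as well, and $L_2 \leq (7n)^q L_1$.

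\smallskip\noindent
{\bf Step 3.} Let $\mathcal{R}$ be the free unital ring on the $2n+q$ generators $X_z$, $z \in \cA \setminus \{1\}$. Every $y \in Q^n$ turns $W$ into a left $\mathcal{R}$-module, with $X_z$ acting as $h \mapsto h \circ z$. In this way, $\EL_n(\mathcal{R})$ acts on every fiber $\{y\} \times W^n$, and thus on $Y$. Let $\Delta$ be the resulting group of permutations. The generators in the second point of Theorem~\ref{thm.known} act as the moves (M3). Taking monomials as entries, we see that $\Delta$ contains the permutation $f_i \leftarrow f_i + f_j \circ z$ for every word $z$ in $\cA$.

An element of $\Lambda_2$ keeps $f$ and replaces every $y_l$ by a word in $\cA$. It therefore conjugates every move (M3) into $\Delta$. So, $\Lambda_2$ normalizes $\Delta$ and $\Lambda_3 = \Delta \Lambda_2$. In every unitary representation of $\Lambda_3$, we then have $P_{\Lambda_3} = P_\Delta P_{\Lambda_2}$, so that
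$$\|\xi - P_{\Lambda_3}\xi\| \leq \|\xi - P_\Delta \xi\| + \|\xi - P_{\Lambda_2}\xi\| \; .$$
By Theorem~\ref{thm.known}, we get that $L_3 \leq C_0 \sqrt{3n+q} + L_2$. Note also that the moves (M3) with $z=1$ generate the natural action of $\GL_n(\K)$ on $W^n$.

\smallskip\noindent
{\bf Step 4.} We adjoin the moves (M4), first for $b=1$ and then for $b=2$. For $v \in \K^n$, let $t(v)$ replace every $f_i$ by $f_i + v_i h_b$. The $t(v)$ with $v \neq 0$ are conjugate under $\GL_n(\K)$. They commute with all moves (M1), (M2) and (M4). The move $f_i \leftarrow f_i + f_j \circ z$ commutes with $t(e_l)$ for all $l \neq j$. By Proposition~\ref{prop.abelian}, $L_4 \leq (7n)^2 L_3$.

\smallskip\noindent
{\bf Step 5.} For $A \in M_n(\K)$, let $t(A)$ be the permutation that keeps $f$ and replaces every $y_i$ by $\rho_{v_i} \, y_i$, where $v_i = \sum_j A_{ij} f_j(0)$. Then $t$ is a homomorphism and the $t(e_{ij})$ are the moves (M5).

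If $A$ has rank one, we have $t(A) = \lambda_{J,g}$, where $J \neq \emptyset$ and $g(f)$ is the translation by a nontrivial linear combination of $f_1(0),\ldots,f_n(0)$. Conjugating by $\GL_n(\K)$, we may assume that this combination is $f_1(0)$. By \eqref{eq.conj}, $t(A)$ is then conjugate to $t(e_{11})$. This is the first assumption of Proposition~\ref{prop.abelian}, with $p=n$.

The move $t(e_{kl})$ only changes $y_k$, and only depends on $y_k$ and $f_l$. So it commutes with
\begin{itemize}
\item a move (M1) with indices $i,j$, if $k \notin \{i,j\}$,
\item a move (M2) with index $i$, if $k \neq i$,
\item the move $f_i \leftarrow f_i + f_j \circ z$, if $l \neq i$ and $z$ is not one of the symbols $y_k^{\pm 1}$,
\item a move (M4) with index $i$, if $l \neq i$.
\end{itemize}
In every case, at most two rows and one column are excluded. So, $L(\Lambda,S) = L_5 \leq 7n L_4$, and the lemma follows by combining the five estimates.
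\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.local}]
Property~1 follows from Lemma~\ref{lem.polynomial}. Property~2 holds because every move changes at most one of the $y_i$.

To prove property~3, fix $i \neq j$ and $h \in \{h_1,h_2\}$. Consider the following three moves in $S$, all of which have trivial square:
$$\alpha : f_1 \leftarrow f_1 + f_2 \circ y_j \;\; , \qquad \beta : f_2 \leftarrow f_2 + h \;\; , \qquad \mu : y_i \leftarrow \rho_{f_1(0)} \, y_i \; .$$
The element $\nu = (\alpha\beta)^2$ restores $f_2$ and adds $(f_2 + h) \circ y_j + f_2 \circ y_j$ to $f_1$. So, $\nu$ is the permutation $f_1 \leftarrow f_1 + h \circ y_j$. Since $\mu$ does not change $y_j$, the element $(\mu\nu)^2$ restores $f_1$, and it multiplies $y_i$ on the left by the translations by $f_1(0) + h(y_j(0))$ and by $f_1(0)$. We conclude that $\Lambda$ contains the permutation
$$y_i \leftarrow \rho_{h(y_j(0))} \, y_i \; .$$
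Its effect on the values $y_1(0),\ldots,y_n(0)$ is to add $h(y_j(0))$ to $y_i(0)$.

For $h = h_1$, this effect is $x'_i \leftarrow x'_i + x_j$. For $h = h_2$, with the roles of $i$ and $j$ reversed, it is $x_j \leftarrow x_j + x'_i$. Applying the first, the second and again the first of these permutations, we find $\varsigma \in \Lambda$ that exchanges the values of $x'_i$ and $x_j$ and keeps all the other values $x_l$ and $x'_l$.

Let $\gamma \in \cG$. By (M2), the permutation $\lambda_0 : y_i \leftarrow \gamma \, y_i$ belongs to $\Lambda$. It applies $\gamma$ to the pair $(x_i,x'_i)$. Then $\lambda = \varsigma \lambda_0 \varsigma$ applies $\gamma$ to the pair $(x_i,x_j)$ and keeps all the other values.
\end{proof}

\section{Approximate representations: proof of Theorem~\ref{thm.A}}

For sequences $(d_m)$ and $(r_m)$ of positive integers, we denote by $v \mapsto v \ot 1$ the natural embedding of $\cQ(d_m)$ into $\cQ(d_m r_m)$. Recall that every unitary in $\cQ(d_m)$ lifts to a sequence of unitary matrices. We deduce Theorem~\ref{thm.A} from the following result.

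\begin{theorem}\label{thm.corona}
Let $v_1,\ldots,v_k$ be unitaries in $\cQ(d_m)$. There exist positive integers $r_m$ and a subgroup of $\cU(\cQ(d_m r_m))$ that has property~(T) and contains $v_1 \ot 1, \ldots, v_k \ot 1$.
\end{theorem}

We start by discretizing the unitary group. The matching argument is the one that Lax used in \cite{Lax71} to approximate measure preserving transformations by permutations.

\begin{lemma}\label{lem.net}
Let $d \in \N$ and $\eps > 0$. There exist a finite vector space $E$ over $\K$ and a map $\theta : E \to \cU(d)$ with the following property. For every bijective isometry $\Phi$ of $\cU(d)$ that preserves the Haar measure, there is a $\pi \in \Sym(E)$ such that $\|\theta(\pi(a)) - \Phi(\theta(a))\| \leq \eps$ for all $a \in E$.
\end{lemma}
\begin{proof}
Let $\mu$ be the Haar probability measure and put $\delta = \eps/6$. Since $\cU(d)$ is compact, connected and without isolated points, we can choose distinct $g_1,\ldots,g_l \in \cU(d)$, with $l \geq 2$, that form a $\delta$-dense set and satisfy $\|g_i - g_{i+1}\| \leq \delta$ for all $i$. Partition $\cU(d)$ into Borel sets $B_1,\ldots,B_l$ such that $g_i$ is nearest among $g_1,\ldots,g_l$ to every point of $B_i$. Each $B_i$ contains a neighborhood of $g_i$, and $B_i \cup B_{i+1}$ has diameter at most $3\delta$.

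Choose $E$ so large that $|E|^{-1} \leq \mu(B_i)$ for all $i$. Since $\mu$ is nonatomic, we can use up $B_1,B_2,\ldots$ in this order to partition $\cU(d)$ into Borel sets $(C_a)_{a \in E}$ of measure $|E|^{-1}$, each of which is contained in some $B_i \cup B_{i+1}$. Pick $\theta(a) \in C_a$.

Given $\Phi$, the matrix with entries $|E| \, \mu(\Phi(C_a) \cap C_b)$ is doubly stochastic. By Birkhoff's theorem, there is a permutation $\pi$ such that $\Phi(C_a) \cap C_{\pi(a)} \neq \emptyset$ for all $a$. Both sets have diameter at most $3\delta$, so that $\|\theta(\pi(a)) - \Phi(\theta(a))\| \leq 6\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.corona}]
Lift each $v_l$ to a sequence of unitaries $v_{l,m}$. Let $\theta_m : E_m \to \cU(d_m)$ be given by Lemma~\ref{lem.net} with $\eps = 1/m$. Applying the lemma to left translations and to the inversion, we find permutations $\pi_{l,m}$ for $l \leq k$, permutations $\mu_{b,m}$ for $b \in E_m$, and a permutation $\iota_m$ of $E_m$, such that
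$$\theta_m(\pi_{l,m}(a)) \approx v_{l,m} \, \theta_m(a) \;\; , \quad \theta_m(\mu_{b,m}(a)) \approx \theta_m(b) \, \theta_m(a) \;\; , \quad \theta_m(\iota_m(a)) \approx \theta_m(a)^{-1}$$
for all $a,b \in E_m$, with errors of norm at most $1/m$. Let $\cG < \prod_m \Sym(E_m \times E_m)$ be generated by the $k+2$ sequences
\begin{equation}\label{eq.gates}
(a,b) \mapsto (\pi_{l,m}(a),b) \;\; , \qquad (a,b) \mapsto (\mu_{b,m}(a),b) \;\; , \qquad (a,b) \mapsto (\iota_m(a),b) \; .
\end{equation}
Take $Y_m$, $x_i$, $\Lambda$ and $S$ as in Theorem~\ref{thm.local}, with $n$ so large that $12 \, n^C \leq 2^{n/2}$.

Put $r_m = |Y_m|$ and let $G$ be the unitary group of $\cQ(d_m r_m)$, where the matrices act on $\C^{d_m} \ot \ell^2(Y_m)$. The permutation matrices on $\ell^2(Y_m)$ define a homomorphism $\Lambda \to G$. We denote by $\overline{\Lambda}$, $\overline{S}$ and $\overline{\lambda}$ the images of $\Lambda$, $S$ and $\lambda \in \Lambda$. Then $L(\overline{\Lambda},\overline{S}) \leq n^C$. Let $s_i \in G$ be the class of the sequence of block diagonal unitaries
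$$\sum_{y \in Y_m} \theta_m(x_i(y)) \ot e_{yy} \; ,$$
and define the homomorphism $\sigma : \F_n \to G$ by $\sigma(a_i) = s_i$. For $\lambda \in \Lambda$, the unitary $\overline{\lambda}^{-1} s_i \overline{\lambda}$ is given by the same formula as $s_i$, with $x_i \circ \lambda$ instead of $x_i$.

We check the assumptions of Proposition~\ref{prop.free}. The second one follows from property~2 in Theorem~\ref{thm.local}. For the first one, consider the set of all $\alpha \in \Aut(\F_n)$ for which there is a $\lambda \in \Lambda$ with
$$\overline{\lambda}^{-1} \, \sigma(w) \, \overline{\lambda} = \sigma(\alpha(w)) \quad\text{for all $w \in \F_n$.}$$
This set is a subgroup of $\Aut(\F_n)$. Apply property~3 in Theorem~\ref{thm.local} to the second and the third sequence in \eqref{eq.gates}. The errors $1/m$ vanish in $\cQ(d_m r_m)$, so that the subgroup contains all the automorphisms $a_i \mapsto a_j a_i$ and $a_i \mapsto a_i^{-1}$, where the other basis elements are fixed. By Nielsen's theorem, these generate $\Aut(\F_n)$. Since $\Aut(\F_n)$ is transitive on the primitive elements, the first assumption holds. So, the group $\langle \overline{\Lambda}, s_1,\ldots,s_n \rangle$ has property~(T).

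Finally, applying property~3 to the first sequences in \eqref{eq.gates}, we find $\lambda_l \in \Lambda$ such that $\overline{\lambda_l}^{-1} s_1 \overline{\lambda_l} = (v_l \ot 1) \, s_1$. So this group contains every $v_l \ot 1$.
\end{proof}

To handle tuples of arbitrary length with one group, we use a tensor product version of the wreath product argument of Neumann and Neumann \cite{NN59}. Write $[g,h] = ghg^{-1}h^{-1}$ and define, for $j \geq 1$, the word
$$w_j(v_1,v_2,v_3,v_4) = \bigl[ v_1^{-j} v_3 v_1^{j} \, , \, v_2^{-j} v_4 v_2^{j} \bigr] \; .$$

\begin{lemma}\label{lem.four}
Let $u_1,\ldots,u_k \in \cU(d)$ and $\eps > 0$. There exist $r \in \N$ and unitaries $v_1,\ldots,v_4$ on $\C^d \ot \C^r$ such that $\|w_j(v_1,\ldots,v_4) - u_j \ot 1\| \leq \eps$ for all $j \leq k$.
\end{lemma}
\begin{proof}
Replacing $u_j$ by $u_j \ot 1$, we may assume that $\pi/d \leq \eps$. Multiplying $u_j$ by a scalar at distance at most $\pi/d$ from $1$, we obtain a unitary $u'_j$ of determinant one. In a basis of eigenvectors, $u'_j$ is the commutator of a diagonal unitary and the cyclic shift. We can thus write $u'_j = [p_j,q_j]$ with $p_j,q_j \in \cU(d)$.

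Consider the tensor product of copies of $\C^d$ indexed by $(\Z/(k+1)\Z)^2$. Let $v_1$ and $v_2$ be the unitaries that shift the tensor factors by $(1,0)$ and by $(0,1)$. Let $v_3$ be the elementary tensor with $p_j$ in position $(j,0)$ for $1 \leq j \leq k$ and with $1$ elsewhere. Similarly, let $v_4$ have $q_j$ in position $(0,j)$.

Then $v_1^{-j} v_3 v_1^j$ is an elementary tensor supported on the first axis, with $p_j$ at the origin, while $v_2^{-j} v_4 v_2^j$ is supported on the second axis, with $q_j$ at the origin. The two axes only meet at the origin. Taking the origin as the first tensor factor, the commutator equals $u'_j \ot 1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.A}]
For all $d,k \in \N$, choose a countable dense subset of $\cU(d)^k$. List all these tuples in one sequence $(u_{1,m},\ldots,u_{k_m,m}) \in \cU(d_m)^{k_m}$, in which each of them occurs infinitely often. Apply Lemma~\ref{lem.four} to the $m$'th tuple, with $\eps = 1/m$. We get four sequences of unitaries, to which we apply Theorem~\ref{thm.corona}. We obtain integers $r_m$ and a Kazhdan group $\Gamma_0 < \cU(\cQ(d_m r_m))$ containing the amplifications of these four unitaries. Let $c_j \in \Gamma_0$ be the value of the word $w_j$ on them.

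Lift every $g \in \Gamma_0$ to a sequence of unitaries $\vphi_m(g)$ on $\C^{d_m} \ot \C^{r_m}$. For all $g,h \in \Gamma_0$, we have $\|\vphi_m(gh) - \vphi_m(g)\vphi_m(h)\| \to 0$. For every $j$, we have $\|\vphi_m(c_j) - u_{j,m} \ot 1\| \to 0$ as $m \to \infty$ with $k_m \geq j$.

Let $u_1,\ldots,u_k \in \cU(d)$, a finite subset $F \subset \Gamma_0$ and $\eps > 0$ be given. By our choice of the sequence, there is an $m$ with $d_m = d$ and $k_m = k$ such that
$$\|\vphi_m(c_j) - u_j \ot 1\| < \eps/4 \quad\text{and}\quad \|\vphi_m(gh) - \vphi_m(g)\vphi_m(h)\| < \eps/4$$
for all $j \leq k$ and $g,h \in F$. Since the $u_j$ are arbitrary, this shows in particular that the elements $c_j$ are distinct. We may thus define $\vphi$ by $\vphi(c_j) = u_j \ot 1$ for $j \leq k$ and $\vphi = \vphi_m$ elsewhere. This map has the required properties.

By \cite[Theorem 6.7]{Sha00}, every Kazhdan group is a quotient of a finitely presented Kazhdan group. Take such a cover $\Gamma \to \Gamma_0$, lift the elements $c_j$ to $\Gamma$ and compose the maps $\vphi$ with the quotient map.
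\end{proof}

\begin{remark}\label{rem.sharp}
Take $d=k=1$ and $u \in \cU(1)$. If $r$ can be chosen independently of $(F,\eps)$, then by compactness, $\Gamma$ has a finite dimensional unitary representation in which $c_1$ acts as the scalar $u$. By \cite{Wan75}, this only happens for countably many $u$. So in Theorem~\ref{thm.A}, the multiplicity must be allowed to grow, and $\vphi$ cannot in general be a representation.

Every Kazhdan group is a quotient of a torsion free hyperbolic Kazhdan group, see \cite{Cor05}. We may therefore also take $\Gamma$ to be torsion free and hyperbolic.
\end{remark}

\section{Embedding theorems: proof of Theorems~\ref{thm.B} and \ref{thm.C}}

Fix $\Gamma$ and $(c_j)$ as in Theorem~\ref{thm.A}. We only use the following consequence of that theorem.

\begin{lemma}\label{lem.extend}
For every sequence $(u_j)$ of unitaries in $\cQ(d_m)$, there exist positive integers $r_m$ and a homomorphism $\vphi : \Gamma \to \cU(\cQ(d_m r_m))$ with $\vphi(c_j) = u_j \ot 1$ for all $j$. The same holds for the tracial ultraproducts $\prod_\omega M_{d_m}(\C)$ and $\prod_\omega M_{d_m r_m}(\C)$.
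\end{lemma}
\begin{proof}
In both cases, lift $u_j$ to a sequence of unitaries $u_{j,m}$. Write $\Gamma$ as an increasing union of finite sets $F_m$. Apply Theorem~\ref{thm.A} to $u_{1,m},\ldots,u_{m,m}$, to $F_m$ and to $\eps = 1/m$. The resulting maps $\vphi_m$ define the homomorphism $\vphi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.B}]
1.\ Let $A \subset \cQ(d_m)$ be a separable C$^*$-subalgebra. Choose a sequence of unitaries $u_j$ that generates the C$^*$-algebra $A + \C 1$, and take $\vphi$ as in Lemma~\ref{lem.extend}. The C$^*$-subalgebra of $\cQ(d_m r_m)$ generated by $\vphi(\Gamma)$ is MF and contains $A \ot 1 \cong A$.

2 and 3.\ Let $H$ be a countable subgroup of the unitary group of $\cQ(d_m)$, resp.\ of $\prod_\omega M_{d_m}(\C)$. Apply Lemma~\ref{lem.extend} to an enumeration of $H$. The group $\vphi(\Gamma)$ is MF, resp.\ hyperlinear. It is a quotient of $\Gamma$, so that it has property~(T), and it contains $H \ot 1 \cong H$.
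\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.C}]
Let $(M,\tau)$ be Connes embeddable, with separable predual. Every separable von Neumann subalgebra of $R^\omega$ is contained in a separable II$_1$ subfactor of $R^\omega$. So we may assume that $M$ is a II$_1$ factor. Choose a sequence of unitaries $u_j$ that generates $M$.

Consider the functions on $\Gamma$ of the form $\tau \circ \vphi$, where $\vphi : \Gamma \to \cU(R^\omega)$ is a homomorphism. They form a convex set, because $p R^\omega p \cong R^\omega$ for every nonzero projection $p \in R^\omega$. By the usual diagonal argument, this set is closed, and hence compact, for pointwise convergence. Let $\cT$ be the compact convex subset of those functions $\chi$ that satisfy
$$\chi(w(c_1,c_2,\ldots)) = \tau(w(u_1,u_2,\ldots)) \quad\text{for every group word $w$.}$$
Embedding $M$ into a tracial ultraproduct of matrix algebras and applying Lemma~\ref{lem.extend}, we see that $\cT$ is nonempty. By the Krein--Milman theorem, $\cT$ has an extreme point $\chi = \tau \circ \vphi$. Put $N = \vphi(\Gamma)'' \subset R^\omega$. By the definition of $\cT$, the assignment $u_j \mapsto \vphi(c_j)$ extends to a trace preserving embedding of $M$ into $N$.

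We claim that $N$ is a factor. Assume that $z \in N$ is a central projection with $0 < \tau(z) < 1$. For $p \in \{z,1-z\}$, put $\chi_p(g) = \tau(p \vphi(g))/\tau(p)$. This function comes from the homomorphism $g \mapsto p\vphi(g)$ into the unitary group of $p R^\omega p \cong R^\omega$. Since $M$ has a unique tracial state, $\chi_p \in \cT$. We have $\chi = \tau(z) \chi_z + \tau(1-z) \chi_{1-z}$, so that $\chi_z = \chi$ by extremality. Then $\tau(zx) = \tau(z)\tau(x)$ for all $x \in N$, which is false for $x = z$. This proves the claim.

Since $N$ contains $M$, it is a II$_1$ factor, and it is Connes embeddable by construction. A II$_1$ factor that is generated by a homomorphic image of a Kazhdan group has property~(T), see the proof of \cite[Theorem 2]{CJ85} or \cite[Theorem 4.1.7]{Pop86}. So, $N$ has property~(T).
\end{proof}

\end{document}
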